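\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\RR}{\mathbb R}
\newcommand{\EE}{\mathbb E}
\newcommand{\La}{\Lambda}
\newcommand{\De}{\Delta}
\newcommand{\om}{\omega}
\newcommand{\eps}{\varepsilon}
\newcommand{\psd}{p_{\mathrm{sd}}}
\newcommand{\cF}{\mathcal F}
\newcommand{\cO}{\mathcal O}
\newcommand{\cK}{\mathcal K}
\newcommand{\Jin}{J^{\mathrm{in}}}
\newcommand{\Jout}{J^{\mathrm{out}}}
\DeclareMathOperator{\cov}{cov}
\DeclareMathOperator{\Piv}{Piv}

\begin{document}

\title{The threshold profile of the random-cluster model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Box-crossing probabilities of the random-cluster model on the square lattice, with cluster-weight $1<q\le4$, are shown to converge throughout the critical window. The limiting profile is continuous and strictly increasing, and the width of the window is regularly varying. Joint crossing probabilities of polygons converge also, so that the model has a near-critical scaling limit. The proof starts from the recently announced convergence of the critical loops. Its main steps are a ratio limit theorem for influences, and a moment bound for a complex combination of independent copies of the model.
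\end{abstract}

\maketitle

\section{Introduction}

A sharp-threshold theorem bounds the length of the interval across which the probability of an increasing event climbs from near $0$ to near $1$. Graham and Grimmett \cite{GG} obtained such a theorem for box-crossings in the planar random-cluster model. One may then ask how long the interval really is, and whether the climb has a limiting shape. The first question was answered, up to constant factors, by Duminil-Copin and Manolescu \cite{DM}. We answer the second when $1<q\le4$.

The method is to expand the crossing probability about the self-dual point. The coefficients are sums of critical correlations between the crossing event and the states of several edges. We show in Section~\ref{sec:ratio} that, seen from afar, an edge acts as a multiple of the crossing event of a small box. This expresses each coefficient in terms of critical crossing probabilities. In Section~\ref{sec:mom} we bound the coefficients well enough that the limit may be taken term by term. Neither step uses an exact solution or the value of any non-universal exponent.

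\section{The model}

\subsection{The threshold at the self-dual point}
The random-cluster model on $\ZZ^2$ has an edge-parameter $p$ and a cluster-weight $q\ge1$, and is self-dual at $\psd=\sqrt q/(1+\sqrt q)$. Formal definitions are in Section~\ref{sec:box}, and \cite{G} is a general reference.

Theorem 3.1 of \cite{GG} bounds the probability of crossing a square of side $k$ by $2\rho_k^{\psd-p}$ when $p<\psd$, where $\rho_k\to0$, and there is a dual bound when $p>\psd$. Beffara and Duminil-Copin \cite{BD} went on to prove that $\psd$ is the critical point. The transition is continuous when $q\le4$ \cite{DST} and discontinuous when $q>4$ \cite{DGHMT}. In the latter case the crossing probability is at most $e^{-ck}$ for all $p<\psd$, and at least $1-e^{-ck}$ for all $p>\psd$, so there is no window to describe.

Let $1<q\le4$. By \cite{DM}, the window has width of order $1/(k^2\De(k))$, where $\De(k)$ is the effect on a single edge of the boundary condition at distance $k$. Define $\kappa\in[4,6)$ by $\sqrt q=-2\cos(4\pi/\kappa)$. It has been found recently that
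\begin{equation}\label{exp}
k^2\De(k)=k^{1/\nu+o(1)},\qquad \nu=\frac{8}{3(8-\kappa)}.
\end{equation}
For $q<4$ see Pei \cite{Pei}, who builds on Liu, Wu and Zhuang \cite{LWZ}; for $q=4$ see \cite{Chen}. These results confine the crossing probability between two bounds inside the window. They do not imply that it converges.

\subsection{Scaling limits}
Near-critical limits are known in two cases. For percolation on the triangular lattice, the analogue of $q=1$, the limit was constructed by Garban, Pete and Schramm \cite{GPS1,GPS2} by resampling pivotal points. For $q=2$ one has discrete complex analysis, see \cite{Park}. Pivotal points do not account for the width of the window when $q>1$, as was shown in \cite{DGP,DM}, and we know of no earlier construction for $q\ne1,2$.

At the self-dual point itself we shall use the following theorem.

\begin{theorem}[{\cite[Theorem 1.1(ii)]{OAI}}]\label{thm:cle}
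Let $1\le q\le4$ and $p=\psd$. The collection of loops separating open from dual clusters in $\ZZ^2$, rescaled by $1/k$, converges in law to the nested whole-plane $\mathrm{CLE}_\kappa$.
\end{theorem}

Here loops are unoriented curves, compared in the uniform spherical distance up to reparametrization. Two collections are $\eps$-close if some partial bijection between them moves each loop by at most $\eps$ and covers all loops of diameter exceeding $\eps$. See also \cite{ADHLM} for the case $q=4$.

Theorem~\ref{thm:cle} and \eqref{exp} are at present in preprint form. We use the first only to prove Proposition~\ref{prop:crit}, and the second only to name an exponent. Sections~\ref{sec:mix}--\ref{sec:mom} depend on neither.

\section{Box-crossings in the critical window}\label{sec:box}

Let $\La_n=[-n,n]^2$ have edge-set $E_n$. The random-cluster measure $\phi^\xi_{\La_n,p}$ gives to $\om\in\{0,1\}^{E_n}$ a weight proportional to
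\[
\Bigl(\frac p{1-p}\Bigr)^{\sum_e\om(e)}q^{k(\om^\xi)}.
\]
The boundary condition $\xi$ is a partition of $\partial\La_n$, and $k(\om^\xi)$ counts the open clusters after the vertices of each block have been identified. The free and wired conditions are written $0$ and $1$. From now on $1<q\le4$ is fixed. There is then a unique infinite-volume measure $\phi_p$ for each $p$. We drop the subscript $p$ when $p=\psd$, and set
\[
\De(n)=\phi^1_{\La_n}(\om(e))-\phi^0_{\La_n}(\om(e)),
\]
where $e$ is an edge at the origin. The relations $\lesssim$ and $\asymp$ hide positive constants that depend only on $q$ and on the shapes under consideration.

Let $H_k$ be the event that $[0,k]\times[0,k-1]$ is crossed from left to right by an open path.

\begin{theorem}\label{thm:main}
Let $1<q\le4$. There exist numbers $w_k>0$ and a continuous, strictly increasing function $F:\RR\to(0,1)$ such that
\begin{equation}\label{main}
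\sup_{0<p<1}\Bigl|\phi_p(H_k)-F\Bigl(\frac{p-\psd}{w_k}\Bigr)\Bigr|\to0\qquad\text{as }k\to\infty.
\end{equation}
They have the following properties.
\begin{enumerate}
\item[(a)] $w_k\asymp1/(k^2\De(k))$, and $w_{\lfloor\lambda k\rfloor}/w_k\to\lambda^{-1/\nu}$ for every $\lambda>0$.
\item[(b)] $F(t)+F(-t)=1$, and $-\log F(-t)\asymp t^\nu$ for $t\ge1$.
\end{enumerate}
\end{theorem}

Since $F$ is strictly increasing, one may normalize $w_k$ by requiring that $\phi_{\psd+w_k}(H_k)=\frac34$. By (a), the width is $k^{-1/\nu}$ multiplied by a slowly varying factor, which is more than \eqref{exp} asserts. We do not determine this factor. It is expected to converge when $q<4$, and to be a power of $\log k$ when $q=4$. Nor do we obtain a formula for $F$. The proof uses the dependence between edges, and so excludes $q=1$; it says nothing about $q<1$.

The convergence is not special to squares. A \emph{quad} is a simple polygon $D$ with axis-parallel edges, whose boundary is divided by four marked points into left, bottom, right and top \emph{sides}. Its \emph{corners} are its vertices and its marked points. Let $D^k$ be any lattice quad obtained by moving the corners of $kD$ through distances $o(k)$, and let $\mathcal C(D^k)$ be the event that an open path in $D^k$ joins its left and right sides.

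\begin{theorem}\label{thm:quads}
Let $1<q\le4$, let $D_1,\dots,D_d$ be quads, and let $A_k$ be a given Boolean combination of the events $\mathcal C(D_j^k)$. Then $\phi_{\psd+tw_k}(A_k)$ converges as $k\to\infty$, locally uniformly in $t\in\RR$. The limit is continuous in $t$, and does not depend on the choice of the $D_j^k$.

The same holds if the edge-parameter is $\psd+tw_k$ in $\La_{Mk}$ and $\psd$ elsewhere, where $M$ is fixed. In this case the limit is a real-analytic function of $t$, and is the ratio of two entire functions.
\end{theorem}

\section{Mixing at the self-dual point}\label{sec:mix}

We work under $\phi=\phi_{\psd}$, and write $\phi(f)$ for the mean of $f$, $\|f\|=\phi(|f|)$, and $\De(r,R)=\De(R)/\De(r)$. We ignore the rounding of lengths to integers, and the half-step shifts needed for dual paths.

Let $\cF_n$ and $\cF_n^c$ be the $\sigma$-fields generated by the edges in, and not in, $E_n$. Let $\pi_n$ (resp., $\xi_n$) be the partition of $\partial\La_n$ induced by the open edges in (resp., not in) $E_n$. Partitions are ordered so that coarser is larger. Given either $\pi_n$ or $\xi_n$, the $\sigma$-fields $\cF_n$ and $\cF_n^c$ are independent. We write $\phi^\pi$ for $\phi(\cdot\mid\pi_n=\pi)$ on $\cF_n^c$, and $\phi^\xi$ for $\phi(\cdot\mid\xi_n=\xi)$ on $\cF_n$. These measures are positively associated and stochastically increasing in the partition, and they remain so when conditioned on the states of any set of edges.

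The following estimates are known. Throughout, $c$ denotes a positive constant.

\begin{enumerate}
\item[(E1)] A rectangle of bounded aspect ratio is crossed in a given direction by an open (resp., dual) path with probability at least $c$, conditional on any states of the edges whose distance from it is at least a fixed multiple of its size \cite{DST}.

\item[(E2)] There exists $\gamma_0\in(0,2)$ with $(r/R)^{\gamma_0}\lesssim\De(r,R)\lesssim(r/R)^c$ for $r\le R$. For $R\ge2r$, the probabilities of crossing $\La_r$ under $\phi^1_{\La_R}$ and $\phi^0_{\La_R}$ differ by an amount $\asymp\De(r,R)$. See \cite[Theorem 1.6(ii), Proposition 1.8]{DM}; the upper bound comes from (E1).

\item[(E3)] If $R\ge2r$, $f$ is $\cF_r$-measurable and $g$ is $\cF_R^c$-measurable, then $|\cov(f,g)|\lesssim\De(r,R)\|f\|\|g\|$ \cite[Theorem 1.6(v)]{DM}. In particular, $\|fg\|\lesssim\|f\|\|g\|$.

\item[(E4)] Four alternating arms cross $\La_R\setminus\La_r$ with probability $\lesssim(r/R)^c\De(r,R)$. This is \cite[Theorem 1.6(iv)]{DM} together with the quasi-multiplicativity of this probability. Three alternating arms cross $\La_R\setminus\La_r$ within a half-plane with probability $\lesssim(r/R)^2$. For these standard facts about arms, see \cite[Section 2.2]{DM}, \cite[Section 6]{DMT} and \cite[Section 2.7]{DKKMO}.

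\item[(E5)] If the corners of $D^k$ are moved by at most $\delta k$, the crossing event changes by a set whose probability tends to $0$ as $\delta\to0$, uniformly in large $k$. This is a standard consequence of (E1) and (E4). The argument is recalled in the proof of Proposition~\ref{prop:crit}.
\end{enumerate}

Fix a finite, possibly empty, family of quads $D_j^k$. The \emph{trace} of $\om$ on a box $Q$ consists of the following data:
\begin{itemize}
\item the partition of $\partial Q$ induced by the open edges of $Q$;
\item for each $j$, the partition that the open edges of $Q\cap D_j^k$ induce on $\partial Q\cap D_j^k$ and the left and right sides of $D_j^k$, each of these sides being regarded as one vertex.
\end{itemize}
Let $\cO_Q$ be generated by the trace and the edges outside $Q$. It decreases as $Q$ grows, and it contains the events $\mathcal C(D_j^k)$. If $f$ depends only on the edges of $Q$, then $\phi(f\mid\cO_Q)$ is a function of the trace, and so it too depends only on the edges of $Q$.

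Call $Q$ \emph{admissible} if it contains no corner and has radius at most $\lambda_0k$. Here $\lambda_0$ is so small that such a box meets each $\partial D_j^k$ in at most one straight segment. When there are no quads, every box is admissible, and we write $\cO_R$ for $\cO_{\La_R}$.

\begin{lemma}\label{lem:decay}
Let $r\le R$.
\begin{enumerate}
\item[(a)] If $Q=x+\La_R$ is admissible, and $f$ has mean zero and depends only on the edges of $x+\La_r$, then $\|\phi(f\mid\cO_Q)\|\lesssim\De(r,R)\|f\|$.
\item[(b)] If $f$ has mean zero and is $\cF_R^c$-measurable, then $\|\phi(f\mid\xi_r)\|\lesssim\De(r,R)\|f\|$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\Piv(s)$ be the event that the trace on $Q$ can be altered by changing edges in $x+\La_s$. We claim that
\begin{equation}\label{piv}
\phi(\Piv(s))\lesssim(s/R)^c\De(s,R).
\end{equation}
To alter the partition of $\partial Q$, two distinct clusters of the annulus must cross it, and (E4) applies.

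Consider the partition belonging to a quad, and let $\rho$ be the distance from $x$ to its boundary, truncated to lie in $[s,R]$. An alteration requires four alternating arms about $x$ from radius $s$ to radius $\rho$. If $8\rho<R$, it requires also three alternating half-plane arms, from radius $4\rho$ to radius $R/2$, about the nearest boundary point. Indeed, on a top or bottom side there must be two distinct open crossing clusters, and on a left or right side there must be one that avoids the side. By (E3) and (E4), the probability is $\lesssim(s/\rho)^c\De(s,\rho)(\rho/R)^2$. Since $\gamma_0<2$, \eqref{piv} follows from (E2).

For (a) we may assume that $R\ge4r$. Let $g$ be $\cO_Q$-measurable with $|g|\le1$. Put $r_j=2^jr$, and let $J$ be maximal with $r_J\le R$. Let $g_j$ be the value of $g$ after all edges of $x+\La_{r_j}$ have been closed. Then $g-g_1$ vanishes off $\Piv(r_1)$. For $j\ge1$, the difference $g_j-g_{j+1}$ does not depend on the edges of $x+\La_{r_j}$, and vanishes off $\Piv(r_{j+1})$. By (E3) and \eqref{piv},
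\[
|\phi(fg)|\lesssim\|f\|\Bigl[\phi(\Piv(r_1))+\sum_{j=1}^{J-1}\De(r,r_j)\phi(\Piv(r_{j+1}))+\De(r,r_J)\Bigr]\lesssim\De(r,R)\|f\|.
\]
For (b), take $g$ to be a function of $\xi_r$, and define $g_j$ by closing all edges outside $\La_{2^{-j}R}$. The estimate is then the same.
\end{proof}

Consider $[-4s,4s]\times[3s,4s]$ and its three rotations about the origin. The \emph{test events} at scale $s$ are the horizontal and vertical open crossings of these four rectangles. Let $Y_s\in\{0,\dots,8\}$ be the number of test events that occur.

\begin{lemma}\label{lem:test}
\begin{enumerate}
\item[(a)] If $\pi\le\pi'$ are values of $\pi_s$, the total variation distance between $\phi^\pi$ and $\phi^{\pi'}$ on $\cF^c_{5s}$ is $\lesssim\phi^{\pi'}(Y_s)-\phi^\pi(Y_s)$.
\item[(b)] If $f$ is increasing and $\cF_s$-measurable, then $\phi^1_{\La_{5s}}(f)-\phi^0_{\La_{5s}}(f)\lesssim\cov(f,Y_s)$.
\end{enumerate}
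\end{lemma}

\begin{proof}
For (b), let $\mu=\phi$. For (a), let $\mu=\phi^\pi$ and $f=d\phi^{\pi'}/d\phi^\pi$. This density is an increasing function of $\xi_s$: it is proportional to $q^{|\pi'\vee\xi_s|-|\pi\vee\xi_s|}$, where $|\cdot|$ counts blocks.

Let $B=\{Y_s=8\}$. On $B$, some open circuit of $\La_{4s}$ surrounds $\La_{2s}$. Condition on the outermost such circuit and its exterior, and use positive association inside. This shows that $\mu(f\mid B)$ is at least the mean of $f$ with $\partial\La_{5s}$ wired, and the latter is the largest value of $\mu(f\mid\cF^c_{5s})$. Now $\mu(B)\ge c$ by (E1), and $Y_s-1_B$ is increasing. Therefore,
\[
\mu(f\mid B)-\mu(f)=\cov_\mu(f,1_B)/\mu(B)\lesssim\cov_\mu(f,Y_s).
\]
In case (a), the density on $\cF^c_{5s}$ is thus at most $1+C[\phi^{\pi'}(Y_s)-\phi^\pi(Y_s)]$, which suffices. In case (b), add the corresponding bound for the free condition, obtained from the dual circuit present on $\{Y_s=0\}$.
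\end{proof}

Let $\sigma_e=\om(e)-\frac12$, which has mean zero by self-duality. Let $g_r$ be the indicator of a left--right open crossing of $\La_r$, minus its mean. For an edge $e$ at the origin, put $I_k=\cov(\sigma_e,Y_k)$; by symmetry it does not matter which edge. Lemma~\ref{lem:test}(b), (E2) and (E3) give
\begin{equation}\label{Ik}
I_k\asymp\De(k),\qquad\cov(g_r,Y_k)\asymp\De(r,k)\quad(r\le k).
\end{equation}
The width in Theorem~\ref{thm:main} will be
\begin{equation}\label{wk}
w_k=\frac{\psd(1-\psd)}{k^2I_k}.
\end{equation}

\section{A ratio limit theorem for influences}\label{sec:ratio}

\begin{theorem}\label{thm:ratio}
There exist $c,r_0>0$ such that the following holds. Let $e$ be an edge at the origin, let $r_0\le r\le R\le k$, and put $a=I_k/\cov(g_r,Y_k)$. Then
\[
\|\phi(\sigma_e-ag_r\mid\cO_R)\|\lesssim(r/R)^c\De(R).
\]
\end{theorem}

Each of $\sigma_e$ and $ag_r$ separately has an effect of order $\De(R)$, so the theorem says that their leading terms agree. It plays the part taken in percolation by the ratio limit theorem of \cite{GPS1}.

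We shall show that, at each scale, a fixed fraction of any influence passes through an annulus that transmits a single bit. Such annuli are a variant of the four-petal flower domains and boosting pairs of \cite{DM}. The conclusion then follows by an argument of Doeblin type.

\subsection{An annulus that transmits one bit}
Let $T_E=[u,2u]\times[-u/4,u/4]$, and let $T_N,T_W,T_S$ be its successive rotations about the origin. Let $G_u$ be the set of configurations $\eta$ on $E_{2u}\setminus E_u$ such that:
\begin{itemize}
\item $T_W$ and $T_E$ are crossed radially by open paths, and $T_N$ and $T_S$ by dual paths;
\item exactly two clusters of $\eta$ meet both $\partial\La_u$ and $\partial\La_{2u}$.
\end{itemize}
For $\eta\in G_u$, let $\Jin$ (resp., $\Jout$) be the event that the two clusters are joined by open edges of $E_{2u}$ (resp., outside $E_u$). Then $\pi_{2u}$ is determined by $\eta$ and the occurrence or not of $\Jin$.

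There exists $c_0>0$ such that $\phi(G_u)\ge c_0$ for large $u$. To see this, use (E1) to produce open crossings of $T_W$ and $T_E$, and dual radial crossings on both sides of each of $T_N$ and $T_S$. Thus, with probability at least $c$, the annulus has two distinct clusters that cross $T_W$ and $T_E$ and keep a distance $cu$ from $T_N\cup T_S$. Condition on a specified pair of such sets being clusters. The remaining edges of the annulus are dominated by the wired measure on the annulus. By (E1) and positive association, with conditional probability at least $c$ there is no third crossing cluster and $T_N$, $T_S$ have dual crossings. The resulting events are disjoint for different pairs, and we sum over the pairs.

The next lemma converts an effect on a crossing event into an effect on the bit. Let $K\ge K_0$, where $K_0$ is a large constant. There are two settings.
\begin{enumerate}
\item[(in)] The \emph{source} is $\pi_s$, $H$ is a test event at scale $s$, $u=Ks$, and $J=\Jin$.
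\item[(out)] The \emph{source} is $\xi_{10s}$, $H$ is the left--right crossing of $[2s,4s]\times[-s,s]$, $u=s/K$, and $J=\Jout$.
\end{enumerate}
Suppose that, for each $\eta$, we are given a random pair $X_\eta\le X'_\eta$ of values of the source. For an increasing event $B$, write
\[
d_\eta(B)=\EE\bigl[\phi^{X'_\eta}(B\mid\eta)-\phi^{X_\eta}(B\mid\eta)\bigr]\ge0.
\]
In setting (out), the connections that define $J$ may use the wirings of the source.

\begin{lemma}\label{lem:glue}
For $\eps>0$ there exists $c=c(\eps,K)>0$ such that the following holds in either setting, for all large $s$. If $G'\subseteq G_u$, $\phi(G')\ge\eps$, and $d_\eta(H)\ge\eps$ for all $\eta\in G'$, then
\[
\sum_{\eta\in G'}\phi(\eta)d_\eta(J)\ge c.
\]
\end{lemma}

\begin{proof}
Let $S$ be the rectangle of $H$. Join its four sides to the near ends of $T_W,T_N,T_E,T_S$ by four corridors, lying between the box of the source and the annulus. Do this in such a way that the two sides connected by $H$ lead to $T_W$ and $T_E$. We call these two corridors \emph{primal}, and the others \emph{dual}. Each corridor is a finite union of rectangles, and at each end it is a straight continuation of the rectangle to which it is attached. Away from the corners of $S$, the corridors are a positive multiple of $s$ apart. Their shapes depend only on $K$ and the choice of $H$.

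Choose $\eta\in G'$ with the sub-probability weights $\phi(\eta)$, and then choose $(X_\eta,X'_\eta)$. Construct $\om\le\om'$, with laws $\phi^{X_\eta}(\cdot\mid\eta)$ and $\phi^{X'_\eta}(\cdot\mid\eta)$, by coupling the conditional laws monotonically in three stages: first on $S$, next on the primal corridors, and finally on the rest. Let $P$ be the resulting measure. By (E3), the laws of $\om$ and $\om'$ are at most $C\phi$ on the edges outside $\La_{2s}$ in setting (in), and on those inside $\La_{5s}$ in setting (out).

The event $B_1=\{\om'\in H,\ \om\notin H\}$ is determined at the first stage, and $P(B_1)\ge\eps^2$. Lengthen $S$, $T_W$ and $T_E$ by $\delta s$ into the primal corridors, and let $U$ be the event that $\om'$ crosses all three lengthened rectangles. By (E5) and the bound on the law of $\om'$, we may fix $\delta=\delta(\eps,K)$ such that $P(B_1\cap U)\ge\eps^2/2$.

Let $U'$ be the event that $\om'$ crosses each of the four added pieces transversally, within its far half, and that these four crossings are joined in pairs along the two corridors. All the paths required may be kept at distance $\delta s/2$ from the edges revealed so far. By (E1), $U'$ has conditional probability at least $c(\delta,K)$ given the first stage. Since $U$ and $U'$ are increasing in $\om'$, conditional positive association gives
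\[
P(B_2)\ge c_2:=c(\delta,K)\eps^2/2,\qquad\text{where }B_2=B_1\cap U\cap U'.
\]
The event $B_2$ is determined at the second stage, and implies that $\om'\in J$.

On $B_2$, the configuration $\om$ has dual crossings of $T_N$, of $T_S$, and of $S$ in the other direction. Lengthen these three rectangles by $\delta's$ into the dual corridors. By (E5), we may fix $\delta'$, depending on $c_2$, such that with $P$-measure at least $c_2/2$ the event $B_2$ occurs and $\om$ has dual crossings of all three lengthened rectangles. The far halves of the added pieces are at distance at least $\delta's/2$ from all edges revealed in the first two stages. We may therefore join up the dual crossings as before, at the cost of a factor $c(\delta',K)$.

The resulting dual path runs through $T_N$, $S$ and $T_S$, and avoids the box of the source. It separates the two clusters, whence $\om\notin J$. Finally, the sum in the lemma equals $P(\om'\in J,\ \om\notin J)$.
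\end{proof}

\subsection{Transport of signed measures}
A \emph{charge at scale $s$} is a signed measure $\alpha$, of total mass zero, on the finite set of values of $\pi_s$. Let $\|\alpha\|=\sup_B|\alpha(B)|$, and write $\alpha(f)=\sum_\pi\alpha(\pi)\phi^\pi(f)$ for $\cF_s^c$-measurable $f$.

Call $\alpha$ \emph{upward} if its integral of every increasing function of $\pi_s$ is non-negative. By Strassen's theorem applied to its positive and negative parts, an upward charge has the form
\begin{equation}\label{strassen}
\alpha=\|\alpha\|\,\EE(\delta_{X'}-\delta_X)
\end{equation}
for some random pair $X\le X'$. The sequence $(\pi_s)$ is a monotone Markov chain. It transports a charge $\alpha$ at scale $s$ to a charge $T_R\alpha$ at any scale $R\ge s$, and it takes upward charges to upward charges.

Fix $k$. For a charge at scale $s\le k$, set
\[
m(\alpha)=\alpha(Y_k),\qquad N(\alpha)=\|\alpha\|\De(s,k).
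\]
By the Markov property, (E3), and Lemma~\ref{lem:decay}(a), we have for $s\le R\le k$ that
\begin{equation}\label{mN}
m(T_R\alpha)=m(\alpha),\qquad|m(\alpha)|\lesssim N(\alpha),\qquad N(T_R\alpha)\lesssim N(\alpha).
\end{equation}

For $\eta\in G_u$, let $\beta_\eta$ be the point mass at the value taken by $\pi_{2u}$ on $\Jin$, minus the point mass at the value taken off $\Jin$. This is an upward charge at scale $2u$. For $G'\subseteq G_u$, put $\beta_{G'}=\sum_{\eta\in G'}\phi(\eta)\beta_\eta$.

\begin{lemma}\label{lem:bit}
If $u$ and $k/u$ exceed suitable constants, and $\phi(G')\ge c_0/2$, then $m(\beta_{G'})\gtrsim\De(u,k)$.
\end{lemma}

\begin{proof}
Given $\eta\in G_u$, the configurations inside and outside the annulus interact only through a factor $q$ on the event $\Jin\cap\Jout$. Let $x$ be the odds of $\Jout$ given $\eta$ and the failure of $\Jin$. The odds given $\eta$ and $\Jin$ are then $qx$. With $b\ge0$ the difference between the means of $Y_k$ given $(\eta,\Jout)$ and given $(\eta,\text{not }\Jout)$,
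\[
m(\beta_\eta)=\frac{(q-1)xb}{(1+x)(1+qx)},\qquad\cov(Y_k,1_{\Jout}\mid\eta)\le\frac{qxb}{(1+x)(1+qx)}.
\]
Hence,
\begin{equation}\label{bitcov}
m(\beta_\eta)\ge(1-q^{-1})\cov(Y_k,1_{\Jout}\mid\eta).
\end{equation}

Take setting (out), with $s=Ku$ and $k\ge10s$, where $K$ is to be chosen. Let $y=\phi(Y_k\mid\xi_{10s})-\phi(Y_k)$. By Lemma~\ref{lem:decay}(b), $\|y\|\lesssim\De(s,k)$. By Lemma~\ref{lem:test}(b), comparison with the box of radius $6k$ centred at $(3s,0)$, and (E2),
\[
\cov(y,1_H)=\cov(Y_k,1_H)\gtrsim\De(s,k).
\]
These constants do not depend on $K$. By (E3), the density of $\phi(\cdot\mid\eta)$ with respect to $\phi$ on $\cF_s^c$ is $1+O(\De(u,s))$. We may therefore fix $K$ such that, for all $\eta$,
\begin{equation}\label{condcov}
\cov(Y_k,1_H\mid\eta)=\cov(y,1_H\mid\eta)\gtrsim\De(s,k).
\end{equation}

Consider the signed measure $\alpha_\eta(\xi)=\cov(Y_k,1_{\{\xi_{10s}=\xi\}}\mid\eta)$. It is upward, by conditional positive association, and $\|\alpha_\eta\|\le\phi(|y|\mid\eta)\lesssim\De(s,k)$. Represent it as in \eqref{strassen} by a pair $X_\eta\le X'_\eta$. Then
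\[
\cov(Y_k,1_B\mid\eta)=\|\alpha_\eta\|\,d_\eta(B),\qquad B=H,\ \Jout.
\]
By \eqref{condcov}, $\|\alpha_\eta\|\asymp\De(s,k)$ and $d_\eta(H)\ge c$. The claim follows from Lemma~\ref{lem:glue} and \eqref{bitcov}.
\end{proof}

\begin{lemma}\label{lem:common}
For $\eps>0$ there exist $K_\eps,c_\eps>0$ such that the following holds whenever $s$ and $k/s$ are large, in terms of $\eps$. Let $\alpha,\tilde\alpha$ be upward charges at scale $s$, with $\alpha(Y_s)\ge\eps\|\alpha\|$ and $\tilde\alpha(Y_s)\ge\eps\|\tilde\alpha\|$. There is an upward charge $\beta$ at scale $R=2K_\eps s$ such that $T_R\alpha-\beta$ and $T_R\tilde\alpha-\beta$ are upward, and
\[
N(\beta)\lesssim m(\beta),\qquad m(\beta)\ge c_\eps\min\{N(\alpha),N(\tilde\alpha)\}.
\]
\end{lemma}

\begin{proof}
We may assume that both charges are non-zero. Take setting (in), and use for every $\eta$ the pair $(X,X')$ of \eqref{strassen}. Some test event $H$ has $\alpha(H)\ge\eps\|\alpha\|/8$. By (E3), we may choose $K=K_\eps$ so large that $d_\eta(H)\ge\eps/16$ and $\phi^{X'}(\eta)\ge\phi(\eta)/2$ for all $\eta$.

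Let $f$ be an increasing function of $\pi_{2u}$. Since $\phi^X(f\mid\eta)$ is increasing in $\eta$,
\[
\phi^{X'}(f)-\phi^X(f)\ge\sum_\eta\phi^{X'}(\eta)\bigl[\phi^{X'}(f\mid\eta)-\phi^X(f\mid\eta)\bigr].
\]
Every term on the right is non-negative. Retain those with $\eta\in G_u$ and take means, to obtain
\[
(T_{2u}\alpha)(f)\ge\tfrac12\|\alpha\|\sum_{\eta\in G_u}\phi(\eta)\,d_\eta(\Jin)\,\beta_\eta(f).
\]

Let $c$ be the constant of Lemma~\ref{lem:glue} for the parameter $\min\{\eps/16,c_0/4\}$. The set of $\eta\in G_u$ with $d_\eta(\Jin)<c$ has measure less than $c_0/4$, since otherwise it would violate that lemma. Remove this set from $G_u$, together with the corresponding set for $\tilde\alpha$. What remains is a set $G'$ with $\phi(G')\ge c_0/2$. Take $\beta=\frac12c\min\{\|\alpha\|,\|\tilde\alpha\|\}\beta_{G'}$, and apply Lemma~\ref{lem:bit}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ratio}]
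All scales $s$ below are such that $s$ and $k/s$ exceed a large constant. Let $\alpha$ be upward at scale $s$, and let $K\ge10$. The partition $\pi_{Ks}$ is determined by the edges outside $\La_{5s}$, unless four arms cross $\La_{Ks}\setminus\La_{5s}$. Thus \eqref{strassen}, Lemma~\ref{lem:test}(a), (E3) and (E4) give
\begin{equation}\label{LY0}
N(T_{Ks}\alpha)\le C_K\,\alpha(Y_s)\De(s,k)+CK^{-c}N(\alpha),
\end{equation}
where $C$ does not depend on $K$.

Fix $K_1$ with $CK_1^{-c}\le\frac1{16}$, and then $\eps_1$ with $C_{K_1}\eps_1\le\frac1{16}$. If $\alpha(Y_s)<\eps_1\|\alpha\|$, then $N(T_{K_1s}\alpha)\le N(\alpha)/8$. If not, Lemma~\ref{lem:common} with $\tilde\alpha=\alpha$ shows that $m(\alpha)\ge c_{\eps_1}N(\alpha)$. In either case, by \eqref{mN},
\begin{equation}\label{LY}
N(T_{K_1s}\alpha)\le\tfrac18N(\alpha)+C_1m(\alpha).
\end{equation}
Let $\cK_A$ be the set of upward charges with $N\le Am$, where $A\ge8C_1$. By \eqref{LY}, transport through any positive power of $K_1$ maps $\cK_A$ into $\cK_{A/4}$.

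Let $\alpha\in\cK_A$. Then $N(\alpha)/A\le m(\alpha)\lesssim N(T_{Ks}\alpha)$. On taking $K$ large in \eqref{LY0}, in terms of $A$, we find that $\alpha(Y_s)\ge\eps_A\|\alpha\|$ for some $\eps_A>0$. Let $L$ be a power of $K_1$ exceeding $2K_{\eps_A}$.

Suppose that $\alpha,\tilde\alpha\in\cK_A$ are at scale $s$, and that $m(\alpha)=m(\tilde\alpha)=m$. Take $\beta$ from Lemma~\ref{lem:common}, and reduce it by a scalar factor until $m(\beta)=\theta m$, where $\theta=\theta(A)>0$ is small. The charges
\[
\alpha_1=T_{Ls}\alpha-T_{Ls}\beta,\qquad\tilde\alpha_1=T_{Ls}\tilde\alpha-T_{Ls}\beta
\]
are upward, and $m(\alpha_1)=m(\tilde\alpha_1)=(1-\theta)m$. Furthermore,
\[
N(\alpha_1),\,N(\tilde\alpha_1)\le(A/4+C\theta)m\le A(1-\theta)m
\]
if $\theta$ is small enough. They therefore lie in $\cK_A$, and the step may be repeated. Since $\alpha_1-\tilde\alpha_1=T_{Ls}(\alpha-\tilde\alpha)$, we obtain after $j$ steps that
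\begin{equation}\label{contract}
N\bigl(T_{L^js}(\alpha-\tilde\alpha)\bigr)\le2A(1-\theta)^jm.
\end{equation}

Now take $s=r$, and
\[
\alpha(\pi)=\phi(\sigma_e1_{\{\pi_r=\pi\}}),\qquad\tilde\alpha(\pi)=a\,\phi(g_r1_{\{\pi_r=\pi\}}).
\]
Both charges are upward, and both have $m=I_k$. By \eqref{Ik} and Lemma~\ref{lem:decay}(a), both lie in $\cK_A$ for some constant $A$. The norm in the theorem is $2\|T_R(\alpha-\tilde\alpha)\|$. Apply \eqref{contract} with the largest permissible $j$ such that $L^jr\le R$, and use \eqref{mN} for the remaining bounded ratio of scales.
\end{proof}

\section{Moments of the edge field}\label{sec:mom}

When $q\le2$, the correlations $\phi(\sigma_e\sigma_f)$ are summable at no better than a logarithmic rate, and close pairs of edges dominate the moments of $\sum_e\sigma_e$. We cancel such terms with independent copies and roots of unity. The device is that of Cartier's formula for cumulants, see \cite{Syl}. The bound that results is a relative of the Onsager inequalities used for imaginary chaos \cite{JSW}.

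Fix an integer $n\ge2$ such that $\gamma:=\gamma_0n/(n-1)<2$, and let $\zeta=e^{2\pi i/n}$. Let $\om^{(0)},\dots,\om^{(n-1)}$ be independent with law $\phi$, write $\EE$ for their joint mean, and put
\[
\tau_e=\sum_{j=0}^{n-1}\zeta^j\om^{(j)}(e)=\sum_{j=0}^{n-1}\zeta^j\sigma_e^{(j)}.
\]
A cyclic shift of the copies preserves their law and multiplies each $\tau_e$ by $\zeta$. Therefore,
\begin{equation}\label{vanish}
\EE(\tau_{e_1}\cdots\tau_{e_l})=0,\qquad1\le l<n,
\end{equation}
for all edges $e_1,\dots,e_l$, distinct or not.

The last inequality of (E3) holds for the product measure, with a larger constant. So does Lemma~\ref{lem:decay}(a). To see this, let $U$ be conditional expectation given $\cO_Q$, and $V$ the mean, for one copy. Both are $L^1$-contractions, and $U^{\otimes n}-V^{\otimes n}$ is a sum of $n$ tensor products, each having $U-V$ as a factor.

Let $A$ be an event determined by the crossings of the quads $D_j^k$ in $\om^{(0)}$. Let $e_1,\dots,e_m$ be edges, with lower-left endvertices $x_1,\dots,x_m$. A \emph{forest} will mean a forest whose vertices are these $m$ labelled points and the corners of the quads, and each of whose trees contains at most one corner. The length $|f|$ of a link $f$ is measured in the supremum norm.

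\begin{theorem}\label{thm:mom}
There is a constant $C$ such that, for all $m\ge1$ and every power of two $\ell\in[1,\lambda_0k]$,
\begin{equation}\label{forest}
\Bigl|\EE\Bigl(1_A\prod_{i=1}^m\tau_{e_i}\Bigr)\Bigr|\le(C\De(\ell))^m\sum_{\text{forests}}\ \prod_f\Bigl(\frac\ell{1+|f|}\Bigr)^\gamma1_{\{|f|\le\ell\}}.
\end{equation}
Consequently, for each $M$ there exists $C_M$ such that
\begin{equation}\label{sum}
\sum_{e_1,\dots,e_m\in E_{Mk}}\Bigl|\EE\Bigl(1_A\prod_{i=1}^m\tau_{e_i}\Bigr)\Bigr|\le\bigl(C_Mk^2\De(k)m^{\gamma_0/2}\bigr)^m.
\end{equation}
\end{theorem}

\begin{proof}
Let $\ell=2^J$. For $0\le j\le J$, join two vertices if their distance is at most $2^j$, and call the components the \emph{groups} at level $j$. A group is \emph{small} if it has fewer than $n$ points and no corner. Any two groups are nested or disjoint, so there are at most $2m$ distinct small groups.

A small group $S$ is a group at the levels in some interval $[a,b)$, where $b\le J+1$. Choose a point $x_S$ of $S$. All points of $S$ are within $(n-1)2^a$ of $x_S$, and all other vertices are more than $2^{b-1}$ away. Call $S$ \emph{isolated} if $2^{b-a}\ge64n$. In this case let $Q_S^-$ and $Q_S^+$ be the boxes centred at $x_S$ with radii $2n2^a$ and $2^b/16$. These boxes have the following properties.
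\begin{itemize}
\item $Q_S^+$ is admissible, and its double contains no edge $e_i$ with $i\notin S$.
\item The doubles of $Q_S^+$ and $Q_{S'}^+$ are disjoint when $S$ and $S'$ are disjoint.
\item $Q_S^-$ contains the edges of $S$, and contains $Q_{S'}^+$ whenever $S'\subsetneq S$.
\end{itemize}

For isolated $S$, let $f_S$ be the conditional mean of $\prod_{i\in S}\tau_{e_i}$ given the $\sigma$-fields $\cO_{Q_S^+}$ of all the copies. In this product, replace the factors belonging to each maximal isolated $S'\subsetneq S$ by $f_{S'}$, and call the result $h_S$. The conditional mean of $h_S$ is still $f_S$. Moreover, $h_S$ depends only on the edges of $Q_S^-$, and has mean zero by \eqref{vanish}. By Lemma~\ref{lem:decay}(a),
\[
\|f_S\|\lesssim\De(2^a,2^b)\|h_S\|.
\]
By (E3), $\|h_S\|$ is at most $\prod_{S'}C\|f_{S'}\|$, multiplied by $n$ for each factor $\tau$ that remains.

The event $A$ is measurable with respect to every $\cO_{Q_S^+}$, so the same replacements may be made on the left side of \eqref{forest}. A small group that is not isolated has $\De(2^a,2^b)\asymp1$. By induction over the groups,
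\begin{equation}\label{groups}
\Bigl|\EE\Bigl(1_A\prod_i\tau_{e_i}\Bigr)\Bigr|\le C^m\prod_{S\text{ small}}\De(2^{a(S)},2^{b(S)})=C^m\prod_{j=0}^J\De(2^j,2^{j+1})^{m-u_j},
\end{equation}
where $m-u_j$ is the number of small groups at level $j$.

The sequence $u_j$ is non-decreasing and bounded by $m$. With $u_{-1}=0$, the last product equals
\[
\De(1,2\ell)^m\prod_{j=0}^J\De(2^j,2\ell)^{-(u_j-u_{j-1})}\le(C\De(\ell))^m\,2^{\gamma_0\sum_ju_j},
\]
by (E2). Let $m-v_j$ be the number of groups at level $j$ having no corner. A group with $l$ points contributes $l$ to both $u_j$ and $v_j$ if it has a corner, and $l-1$ to both if it is small. Otherwise $l\ge n$, and it contributes $l$ to $u_j$ and $l-1$ to $v_j$. Hence $\gamma_0u_j\le\gamma v_j$.

Build a forest by adding links of length at most $\ell$ in order of length, omitting any that would create a cycle or connect two corners. It has exactly $v_j$ links of length at most $2^j$. Therefore $2^{\sum_jv_j}\le\prod_f4\ell/(1+|f|)$, and \eqref{forest} follows.

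To sum \eqref{forest}, root each tree, at its corner if it has one, and sum over the positions of the leaves first. Since $\gamma<2$, each link contributes at most $C\ell^2$, and each root other than a corner contributes $|E_{Mk}|$. A rooted forest is determined by the choice, for each point, of a parent or of none. The left side of \eqref{sum} is thus at most
\[
(C\De(\ell))^m\bigl(|E_{Mk}|+Cm\ell^2\bigr)^m.
\]
If $\sqrt m\le\lambda_0k$, take $\ell\asymp k/\sqrt m$ and note that $\De(\ell)\lesssim m^{\gamma_0/2}\De(k)$. If $\sqrt m>\lambda_0k$, then $1/\De(k)\lesssim m^{\gamma_0/2}$, and the trivial bound $(n|E_{Mk}|)^m$ suffices.
\end{proof}

\section{Proofs of Theorems \ref{thm:main} and \ref{thm:quads}}

We begin by reading crossing events from loops.

\begin{prop}\label{prop:crit}
For any quads $D_1,\dots,D_d$, the joint law under $\phi$ of the events $\mathcal C(D_j^k)$ converges, to a limit that depends only on the $D_j$.
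\end{prop}

\begin{proof}
Orient each lattice loop with the open cluster on its left. We show first that the oriented loops converge. By Theorem~\ref{thm:cle}, we may couple the unoriented loops so that they converge almost surely. Almost surely, no CLE loop passes through a rational point, and distinct loops wind around distinct non-empty sets of rational points. Winding numbers are continuous, and lattice loops are disjoint simple curves. Hence, for any two limiting loops, the limit determines whether one of their approximants eventually surrounds the other, and which.

Orientations alternate with the depth of nesting, and only finitely many loops lie between two nested limiting loops. The limit therefore determines all orientations up to a simultaneous reversal. By self-duality, any subsequential limit of the oriented loops is invariant in law under this reversal. Thus the limit is unique.

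Fix a quad, and call a maximal piece of a loop inside it an \emph{arc}. The quad is crossed if some arc joins left to right, and is not crossed if some arc joins top to bottom. Suppose that neither holds, and that some arc joins the left and bottom sides. The outermost such arc, as seen from their common corner, borders on its outer side an open or dual cluster of the quad. This cluster meets all four sides, since otherwise a further arc would cut it off. The quad is crossed if and only if the cluster is open, and this may be read from the orientation of the arc.

Rescale by $1/k$, and choose $\rho\gg\rho'\gg\rho''\gg\delta$ in turn. With probability as close to $1$ as we please, the following hold for large $k$.
\begin{enumerate}
\item[(i)] Some arc joining the left and bottom sides stays at distance $\rho$ from their common corner.
\item[(ii)] No loop of diameter at least $\rho/10$ comes within $\rho'$ of a corner.
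\item[(iii)] At no boundary point further than $\rho'/2$ from the corners do three half-plane arms run from radius $10\rho''$ to $\rho'/4$, or from radius $10\delta$ to $\rho''$.
\end{enumerate}
Indeed, (i) and (ii) follow from (E1). By (E4) and a union bound, (iii) fails with probability $\lesssim\rho''/\rho'^2+\delta/\rho''^2$.

Two strands of loop that cross a half-annulus produce three arms. So, under (ii) and (iii), a macroscopic arc comes within $2\delta$ of the boundary only within $O(\rho'')$ of its ends. Also, the ends of distinct macroscopic arcs are further apart than this, once the numerical factor $10$ in (iii) is taken large enough.

Now take two configurations satisfying (i)--(iii), whose oriented loops are $\delta$-close, in two quads that are $\delta$-close. Their macroscopic arcs then correspond, with the same orientations, joining the same sides, and with their ends in the same order. By the rule above, the two crossing indicators are equal. Applied to one configuration and two quads, this proves (E5). Applied to two different mesh sizes, it shows that the joint laws form a Cauchy sequence.
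\end{proof}

\begin{lemma}\label{lem:corr}
Let $x_1,\dots,x_m\in\RR^2$ be distinct points, none lying on any $\partial D_j$, and let $e_i$ be an edge at $kx_i+o(k)$. Then $I_k^{-m}\phi(1_{A_k}\sigma_{e_1}\cdots\sigma_{e_m})$ converges as $k\to\infty$. In addition, $I_{\lfloor\lambda k\rfloor}/I_k$ has a finite positive limit for every $\lambda\in(0,1)$.
\end{lemma}

\begin{proof}
Choose $\lambda\in(0,1)$ such that the boxes of radius $3\lambda$ about the $x_i$ are disjoint and avoid the $\partial D_j$. Let $0<\eps<\lambda$, $R=\lambda k$ and $r=\eps k$. Let $Q_i$ and $g_{r,i}$ be the translates of $\La_R$ and $g_r$ to an endvertex of $e_i$. The trace on $Q_i$ is just the partition of $\partial Q_i$. In
\[
\phi\Bigl(1_{A_k}\prod_i\sigma_{e_i}\Bigr)\qquad\text{and}\qquad\phi\Bigl(1_{A_k}\prod_iag_{r,i}\Bigr),
\]
we may replace the $i$th factor by its conditional mean given $\cO_{Q_i}$. These conditional means have norms $\lesssim\De(R)$ by Lemma~\ref{lem:decay}(a) and \eqref{Ik}. By Theorem~\ref{thm:ratio}, corresponding ones differ in norm by $\lesssim(\eps/\lambda)^c\De(R)$. Exchange them one at a time, using (E3), and divide by $I_k^m$, to obtain
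\[
\frac{\phi(1_{A_k}\prod_i\sigma_{e_i})}{I_k^m}=\frac{\phi(1_{A_k}\prod_ig_{r,i})}{\cov(g_r,Y_k)^m}+O(\eps^c).
\]
The error is uniform in large $k$. For fixed $\eps$, the fraction on the right converges by Proposition~\ref{prop:crit}, its denominator being bounded below by \eqref{Ik}. As $\eps$ is arbitrary, the left side is a Cauchy sequence.

Similarly, for any $\lambda\in(0,1)$, Theorem~\ref{thm:ratio} gives
\[
\frac{I_{\lfloor\lambda k\rfloor}}{I_k}=\frac{\cov(g_r,Y_{\lfloor\lambda k\rfloor})}{\cov(g_r,Y_k)}+O(\eps^c).
\]
Thus the ratio converges, and its limit is finite and positive by \eqref{Ik} and (E2).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:quads}]
By inclusion--exclusion, we may assume that $A_k$ is increasing. Let
\[
Z_A(h)=\phi\Bigl(1_A\exp\Bigl\{h\sum_{e\in E_{Mk}}\om(e)\Bigr\}\Bigr),
\]
and let $\Omega$ be the sure event. If the edge-parameter is $p$ in $\La_{Mk}$ and $\psd$ elsewhere, the probability of $A$ is $Z_A(h)/Z_\Omega(h)$, where $e^h=p(1-\psd)/((1-p)\psd)$. By \eqref{wk}, $p=\psd+tw_k$ corresponds to $h=(t+o(1))/(k^2I_k)$.

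For complex $z$ and $h=z/(k^2I_k)$, define
\[
\Psi_A^k(z)=Z_A(h)\prod_{j=1}^{n-1}Z_\Omega(\zeta^jh)=\sum_{m\ge0}\frac{z^m}{m!}\,\frac1{(k^2I_k)^m}\sum_{e_1,\dots,e_m\in E_{Mk}}\EE\Bigl(1_A\prod_i\tau_{e_i}\Bigr).
\]
By \eqref{sum}, the coefficient of $z^m$ is at most $C^mm^{\gamma_0m/2}/m!$ in modulus, uniformly in $k$. Since $\gamma_0<2$, this majorant defines an entire function.

For fixed $m$, regard the normalized inner sum as a sum, over the $2^m$ choices of edge-directions, of integrals of step functions of the rescaled positions $x_1,\dots,x_m$. On expanding each $\tau_{e_i}$, an integrand becomes a finite sum of products of the quantities in Lemma~\ref{lem:corr}. It therefore converges almost everywhere.

By \eqref{forest} with $\ell\asymp k$, the integrand is at most a constant multiple of a sum over forests of $\prod_f\max\{1,|f|^{-\gamma}\}$, where $|f|$ is now a rescaled length. These bounds are uniformly integrable, because $\gamma<2$. Hence every coefficient converges. It follows that $\Psi_{A_k}^k$ and $\Psi_\Omega^k$ converge locally uniformly to entire functions $\Psi_A$ and $\Psi_\Omega$, and $\Psi_\Omega(0)=1$.

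At every real $t$ with $\Psi_\Omega(t)\ne0$, the probability of $A_k$ converges to $\Psi_A(t)/\Psi_\Omega(t)$. This meromorphic function takes values in $[0,1]$ at such points, so it has no real poles. The probabilities are monotone in $t$ and the limit is continuous, so the convergence holds for all real $t$, locally uniformly. This proves the second part of the theorem.

Suppose that the quads $D_j^k$ lie in $\La_{M_0k}$, and let $M>M_0$. On $\La_{Mk}$, both $\phi_p$ and the measure just considered are mixtures of the $\phi^\xi_{\La_{Mk},p}$. If $p\le\psd$, the usual monotone coupling and (E1) show that the probabilities of $A_k$ under any two of these differ by at most
\[
\phi^1_{\La_{Mk},\psd}(\La_{M_0k}\leftrightarrow\partial\La_{Mk})\lesssim(M_0/M)^c.
\]
The same bound holds for $p\ge\psd$ by duality. It is uniform in $p$ and $k$, and the first part of the theorem follows on letting $M\to\infty$.
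\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Theorem~\ref{thm:quads}, $F(t)=\lim_k\phi_{\psd+tw_k}(H_k)$ exists, and is continuous and non-decreasing.

The first claim of (a) is \eqref{Ik}. By Lemma~\ref{lem:corr} and the characterization theorem \cite[Theorem 1.4.1]{BGT}, $k^2I_k$ is regularly varying. Its index is $1/\nu$ by \eqref{exp}, and (a) is proved.

By duality, $\phi_p(H_k)+\phi_{p_{\mathrm d}}(H_k)=1$, where $p_{\mathrm d}$ is the dual parameter. The map $p\mapsto p_{\mathrm d}$ has derivative $-1$ at $\psd$, whence $F(t)+F(-t)=1$.

Let $L(p)$ be the least $l$ for which the $\phi_p$-probability of crossing $\La_l$ lies outside $[\delta,1-\delta]$, where $\delta$ is any sufficiently small constant. We use four facts from \cite{DM}, valid for $p$ near $\psd$.
\begin{enumerate}
\item[(i)] $L(p)^2\De(L(p))\asymp1/|p-\psd|$ (Section 1.4).
\item[(ii)] (E1) holds for $\phi_p$ at scales up to $L(p)$ (Theorem 2.1).
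\item[(iii)] $\phi_p(\La_l\leftrightarrow\partial\La_{2l})\le e^{-cl/L(p)}$ for $p<\psd$ and $l\ge L(p)$ (Proposition 2.13).
\item[(iv)] For $l\le L(p)$, the derivative in $p$ of the probability of crossing $\La_l$ is $\gtrsim l^2\De(l)$ (Corollary 1.7 and Theorem 1.6(iii)).
\end{enumerate}

Let $p=\psd-tw_k$ with $t\ge1$. By (i) and regular variation, every limit point of $k/L(p)$ is $\asymp t^\nu$. By (ii) with positive association, and by (iii),
\[
e^{-Ct^\nu}\le F(-t)\le Ce^{-ct^\nu}.
\]
Together with $F(-t)\le\frac12$, this proves (b). In particular, $F$ is a continuous distribution function, and so the convergence of the monotone functions $t\mapsto\phi_{\psd+tw_k}(H_k)$ is uniform. This is \eqref{main}.

Finally, let $|t|\le T$ and $p=\psd+tw_k$. By (i), $k\le C_TL(p)$. By (ii) and positive association, the crossing probabilities of all squares of side at most $2k$ are then bounded away from $0$ and $1$. After reducing $\delta$, in terms of $T$, we may assume that $k\le L(p)$. The probability of crossing $\La_{k/2}$ also converges to $F(t)$, and by (iv) its derivative in $t$ is at least $c_Tk^2\De(k)w_k\ge c_T'>0$. Hence $F$ is strictly increasing.
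\end{proof}

\end{document}
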